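# Matching polytopes of random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponential order of the extension complexity of the matching polytope of a random graph. It is $2^{\Theta(n)}$ for random $d$-regular graphs with $d\ge3$, even for the perfect matching polytope. In $G(n,(1+\delta)/n)$, the exponent grows like $\delta^3n$ after the critical window. The proofs rest on a deterministic criterion, which extends Rothvoß's theorem from complete graphs to pseudorandom graphs of any degree.

## 1. Introduction and main results

This paper is about the size of linear programs for *matchings in random graphs*.

The *extension complexity* $\mathrm{xc}(P)$ of a polytope $P$ is the least number of inequalities in a linear system whose solution set projects onto $P$. Let $\mathrm M(G)$ and $\mathrm{PM}(G)$ be the matching and perfect matching polytopes of a graph $G$ on $n$ vertices. Edmonds [Edm] described both with $2^{O(n)}$ inequalities, and far fewer suffice when $G$ is bipartite. Answering a question of Yannakakis [Yan], Rothvoß [Rot] proved that $\mathrm{xc}(\mathrm{PM}(K_n))=2^{\Omega(n)}$. A semidefinite analogue has recently appeared [OAI].

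For *sparse graphs* this gives much less, because the exponent is only the square root of the number of edges of $K_n$. Göös, Jain and Watson [GJW] passed this barrier for independent set polytopes, obtaining $2^{\Omega(n/\log n)}$ for explicit graphs of bounded degree. The preprint [BI] gives exponential bounds for further explicit polytopes. We have seen only part of it, and we claim no priority concerning explicit hard instances.

Our question is what happens for a *typical* graph. Braun, Fiorini and Pokutta [BFP] began the average-case study of extension complexity with stable sets. Austrin and Risse [AR] proved average-case bounds for perfect matchings in algebraic proof systems, and pointed out that these are incomparable with bounds on extension complexity. To our knowledge, the order of $\log\mathrm{xc}$ was not known for the matching polytope of a sparse random graph. We determine it here.

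**Theorem 1.** *There is an absolute constant $c>0$ with the following properties.*

*(a) Fix $d\ge3$, and let $G$ be a uniform $d$-regular graph on an even number $n$ of vertices. With high probability, $\mathrm{xc}(\mathrm{PM}(G))\ge2^{cn}$.*

*(b) With high probability, in the random graph process on an even number $n$ of vertices, every graph $G$ that has a perfect matching satisfies $\mathrm{xc}(\mathrm{PM}(G))\ge2^{cn}$.*

*(c) Let $G=G(n,(1+\delta)/n)$, where $\delta=\delta(n)$.*

- *If $\delta\le Cn^{-1/3}$ for a constant $C$, then $\mathrm{xc}(\mathrm M(G))/n$ is bounded in probability.*
- *If $\delta\to0$ and $\delta^3n\to\infty$, then with high probability*
$$2^{c\delta^3n}\le \mathrm{xc}(\mathrm M(G))\le 2n\cdot2^{\delta^3n}.$$
- *If $\delta$ is bounded below by a positive constant, then with high probability $\mathrm{xc}(\mathrm M(G))=2^{\Theta(n)}$.*

In particular, polynomial-size formulations disappear when $\delta$ passes the order $(\log n/n)^{1/3}$.

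**Remark.** The usual route to average-case bounds, followed in [BFP, AR], is to find a subdivision of a hard graph chosen in advance. It cannot give the exponent $\Omega(n)$ here, whichever hard graph is used. Indeed, let $H$ be connected, with $O(n)$ edges and cyclomatic number $k$. It has $2^{O(n)}$ subdivisions on at most $n$ vertices. For fixed $a$, each has at most $2^{O(n)}n^{1-k}$ copies in $G(n,a/n)$ in expectation. So a subdivision can be expected only if $k=O(n/\log n)$, and then $\mathrm{xc}(\mathrm M(H))\le2^{O(n/\log n)}$ by Lemma 5 below.

We deduce Theorem 1 from a criterion for arbitrary graphs. A graph is *$s$-joined* if there is an edge between any two disjoint sets of at least $s$ vertices. Throughout, we set
$$\varepsilon=1/5000,\qquad \beta=1/200.$$

**Theorem 2.** *For every $D\ge1$ there is $c>0$ such that the following holds for large $n$. Let $G$ be a graph on $n$ vertices that contains a spanning $\varepsilon n$-joined subgraph with at most $Dn$ edges. Then $\mathrm{xc}(\mathrm M(G))\ge2^{cn}$. If $G$ has a perfect matching, then also $\mathrm{xc}(\mathrm{PM}(G))\ge2^{cn}$.*

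Recall that an $(n,d,\lambda)$-graph is a $d$-regular graph on $n$ vertices whose nontrivial eigenvalues are at most $\lambda$ in absolute value.

**Corollary 3.** *Every $(n,d,\lambda)$-graph $G$ with $n$ even and $d\ge10^4\lambda>0$ satisfies $\mathrm{xc}(\mathrm{PM}(G))=2^{\Theta(n)}$, with absolute constants.*

The case $d=n-1$ is Rothvoß's theorem, which our proof does not use. Behind Theorem 2 is a bound on the nonnegative rank of a matrix $C_\Gamma$, defined in Section 2.3.

**Theorem 4.** *For every $\Delta\ge1$ there is $c>0$ such that the following holds for large $m$. If $\Gamma$ is a $\beta m$-joined graph on $m$ vertices with maximum degree at most $\Delta$, then $\mathrm{rk}_+(C_\Gamma)\ge e^{cm}$.*

The last step of its proof adapts Rothvoß's comparison of cuts crossed three times with cuts crossed more often, including his use of $2$-intersecting families. The information estimate is the direct sum argument of [BJKS], which was applied to such matrices in [BP, GJW]. The new step lies between the two. We show that a small factorization barely notices changes made along an edge of $\Gamma$. A large expander subgraph then turns this into a statement about arbitrary pairs of vertices, with no logarithmic loss.

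## 2. Definitions

### 2.1. Polytopes

The polytopes $\mathrm M(G)$ and $\mathrm{PM}(G)$ are the convex hulls of the indicator vectors of the matchings and of the perfect matchings of $G$. Extension complexity does not increase under taking faces or projections. In particular, $\mathrm{xc}(\mathrm M(G))$ is monotone under taking subgraphs.

The *nonnegative rank* $\mathrm{rk}_+(C)$ is the least $r$ such that $C(a,y)=\sum_{i=1}^rf_i(a)g_i(y)$ with all $f_i,g_i\ge0$. We use Yannakakis's theorem in the following form ([Yan]; see also [GJW, Section 1.3]). If $C$ records the slacks of some points of $P$ in some inequalities valid for $P$, then
$$\mathrm{rk}_+(C)\le\mathrm{xc}(P)+1.\tag{1}$$
For $\mathrm{PM}(G)$ we use the inequalities saying that a perfect matching has at least one edge leaving each odd vertex set.

**Lemma 5.** *If every component of $G$ has cyclomatic number at most $k$, then $\mathrm{xc}(\mathrm M(G))\le2n\cdot2^k$.*

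*Proof.* The polytope is a product over components, so assume that $G$ is connected and fix a spanning tree. Classify the matchings by their edges outside the tree. Each of the at most $2^k$ classes spans a translate of the matching polytope of a forest, which is described by at most $2n-1$ inequalities. Balas's bound $\mathrm{xc}(\mathrm{conv}\bigcup_jP_j)\le\sum_j(\mathrm{xc}(P_j)+1)$ [Bal] finishes the proof. ∎

### 2.2. Graphs

We write $\partial X$ for the set of vertices outside $X$ that have a neighbour in $X$.

The next lemma extracts a large expander from a joined graph. We delete bad sets one at a time and bound their union, as Lions and Louf do in [LL, Section 4]. The version with one target set and no matching is due to Montgomery [Mon].

**Lemma 6.** *Let $s\ge1$ be an integer, let $G$ be $s$-joined, and let $M_0$ be a matching of $G$. Let $P_1,\dots,P_k$ be vertex sets of size at least $(2k+9)s$. There is a set $Z$ with $|Z|<2ks$, containing both ends or neither end of each edge of $M_0$, such that*
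$$|(\partial X\cap P_j)\setminus Z|\ge2|X|$$
*for all $j$ and all $X\subset V(G)\setminus Z$ with $|X|\le s$.*

*Proof.* Start with $Z,Y_1,\dots,Y_k$ empty. As long as some pair $(X,j)$ violates the conclusion, add $X$ to $Y_j$, and add $X$ and its $M_0$-partners to $Z$. At all times $|Z|\le2\sum_j|Y_j|$, so it suffices to show that no $Y_j$ reaches size $s$.

Consider the first time that some $Y_j$ does. Then $|Y_j|\le2s$ and $|Z|\le2(k+1)s$. By the way $Y_j$ was built,
$$|\partial Y_j\cap P_j|\le|Z|+2|Y_j|\le(2k+6)s.$$
As $G$ is $s$-joined, fewer than $s$ vertices lie outside $Y_j\cup\partial Y_j$. Hence $|P_j|<(2k+9)s$, a contradiction. ∎

We also need a form of the classical bicontraction operation of matching theory. Let $Q_1,\dots,Q_N$ be disjoint paths in $G$, each with an odd number of vertices. The first, third, fifth, … vertices of each path are its *ports*.

A *rung* is a path with an odd number of edges that joins ports of two different $Q_i$ and otherwise avoids all the $Q_i$. Given a family of internally disjoint rungs, let $G^*$ be the simple graph on $\{1,\dots,N\}$ in which $ij$ is an edge when some rung joins $Q_i$ to $Q_j$.

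**Lemma 7.** *We have $\mathrm{xc}(\mathrm M(G))\ge\mathrm{xc}(\mathrm M(G^*))$. If the $Q_i$ cover $V(G)$ and $G^*$ has a perfect matching, then $\mathrm{xc}(\mathrm{PM}(G))\ge\mathrm{xc}(\mathrm{PM}(G^*))$.*

*Proof.* Let $G'$ consist of the $Q_i$ and one rung for each edge of $G^*$. The matchings of $G'$ that cover all its non-port vertices span a face of $\mathrm M(G)$.

Such a matching contains both end edges of a rung or neither; in the first case, call the rung used. Its edges inside $Q_i$ cover all ports of $Q_i$ but one. So the used rungs form a matching of $G^*$. Every matching of $G^*$ arises in this way, because $Q_i$ minus any port has a perfect matching. Projecting onto the first edges of the rungs therefore maps the face onto $\mathrm M(G^*)$.

If the $Q_i$ cover $V(G)$, the same projection maps the face $\mathrm{PM}(G')$ of $\mathrm{PM}(G)$ onto $\mathrm{PM}(G^*)$. ∎

### 2.3. The conflict matrix

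Let $\Gamma=(W,E)$ be a graph. A $\{0,1\}$-colouring is *even* or *odd* according to its number of ones. If $\eta$ is a colouring of $W$ and $S\subset W$, then $\eta+S$ is obtained by changing the colours on $S$.

A *row* is a pair $a=(R,z)$, where $R$ is a matching of $\Gamma$ and $z$ is an even colouring of $W\setminus V(R)$. A *column* is an odd colouring $y$ of $W$. The *conflicts* between $a$ and $y$ are:

- the vertices $v\notin V(R)$ with $z(v)\ne y(v)$;
- the edges $uv\in R$ with $y(u)\ne y(v)$.

The number of conflicts is odd, by parity. We define $C_\Gamma(a,y)$ to be this number minus one.

## 3. Proof of the main result: Theorem 1

Here we assume Theorem 2, which is proved in Sections 4 and 5. We will repeatedly use the following union bound.

(★) *Suppose that, in a random graph on $N\to\infty$ vertices, any two given disjoint sets of size $\lceil\varepsilon N\rceil$ have no edge between them with probability at most $5^{-N}$. Then the graph is $\varepsilon N$-joined with high probability.*

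This holds because there are at most $4^N$ pairs of sets.

### 3.1. Regular graphs

For even $n$, the uniform $d$-regular graph is contiguous to the union of a uniform Hamilton cycle and $d-2$ uniform perfect matchings, conditioned to be edge-disjoint [Wor, Section 4]. The conditioning event has probability bounded away from zero. By passing to a face, it is therefore enough to treat the union $G$ of a fixed Hamilton cycle and one uniform perfect matching.

Fix an odd integer $L\ge30/\varepsilon^2$, and let $N$ be the even integer with $NL\le n<(N+2)L$. Cut the cycle into $N-1$ paths of $L$ vertices and one last path. The last path also has an odd number of vertices, at least $L$. Take as rungs all edges between ports of different paths. Then $G^*$ has at most $LN$ edges. It has a perfect matching, since consecutive paths are adjacent at their ends.

Two disjoint families of $\lceil\varepsilon N\rceil$ paths have at least $u=\varepsilon n/3$ ports each. Reveal, one at a time, the partners of the ports of the first family in the random matching. There are at least $u/2$ steps. Until a port of the second family is hit, each step hits one with probability at least $u/n$. So the probability that there is no rung between the families is at most
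$$e^{-u^2/(2n)}=e^{-\varepsilon^2n/18}\le5^{-N}.$$
Part (a) follows from (★), Theorem 2 and Lemma 7.

### 3.2. The random graph process and pseudorandom graphs

Run the process by giving the edges independent uniform labels in $[0,1]$. At time $p=2/(\varepsilon^2n)$, with high probability, the graph has $O(n)$ edges and an isolated vertex, and it is $\varepsilon n$-joined by (★). Every graph of the process that has a perfect matching then contains this graph. Theorem 2 gives part (b).

*Proof of Corollary 3.* By the expander mixing lemma, two disjoint sets of size $s=\lceil\varepsilon n\rceil$ are joined by at least $ds^2/n-\lambda s\ge d\varepsilon^2n/2$ edges. Keep each edge independently with probability $\min(1,4/(\varepsilon^2d))$. By (★) and Markov's inequality, some outcome is $\varepsilon n$-joined and has at most $4n/\varepsilon^2$ edges.

An $(n,d,\lambda)$-graph with $n$ even and $d-\lambda\ge2$ has a perfect matching [KS, Section 4]. Hence Theorem 2 applies. The upper bound is Edmonds's. ∎

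### 3.3. The Erdős–Rényi graph

**Upper bounds.** If $\delta\le Cn^{-1/3}$, the largest cyclomatic number of a component is bounded in probability [JLR, Chapter 5]. If $\delta\to0$ and $\delta^3n\to\infty$, then with high probability the largest component has cyclomatic number $(2/3+o(1))\delta^3n$, and the others have at most one cycle each [JLR, DKLP]. Lemma 5 gives the first two upper bounds in (c), and Edmonds's description gives the third.

**Lower bound when $\delta$ is bounded below.** By monotonicity, we may fix $\delta>0$. The graph contains the union of independent graphs $G_1=G(n,(1+\delta/2)/n)$ and $G_2=G(n,\delta/(2n))$. With high probability, $G_1$ has a path on at least $\alpha n$ vertices, for some $\alpha=\alpha(\delta)>0$ [AKS].

Fix an odd $L\ge30/(\delta\varepsilon^2\alpha)$ and take $N=\lfloor\alpha n/L\rfloor$ disjoint subpaths of $L$ vertices. Use the edges of $G_2$ between ports as rungs. With high probability there are $O(N)$ of them.

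Two disjoint families of $\lceil\varepsilon N\rceil$ paths have at least $\varepsilon\alpha n/3$ ports each. They have no rung between them with probability at most $e^{-\delta\varepsilon^2\alpha^2n/18}\le5^{-N}$. We conclude by (★), Theorem 2 and Lemma 7.

**Lower bound when $\delta\to0$.** We use the contiguous model of Ding, Kim, Lubetzky and Peres [DKLP, Theorem 2 and Section 3]. To prove that a property of the largest component holds with high probability, it suffices to prove it for the following graph.

1. Take a configuration model with $\nu=(4/3+o(1))\delta^3n$ vertices, all of degree at least $3$, and total degree $(3+o(1))\nu$.
2. Replace its edges by paths of independent, identically distributed geometric lengths, with mean tending to infinity.
3. Attach trees, which we will not use.

Vertices of degree above $3$ carry $o(\nu)$ half-edges. For large $n$, each length is odd with a probability in $[1/2,3/5]$. Fix a small absolute constant $\alpha>0$ and put
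$$L=\lfloor1/(100\alpha^2)\rfloor,\qquad t=\lfloor\alpha\nu/(2L)\rfloor.$$

We reveal the pairing gradually. A vertex is *fresh* if it has degree $3$ and has not been visited. An *attempt* starts at a fresh vertex and tries to make $L$ steps. In a step, we reveal the partner of an unpaired half-edge at the current vertex. If the partner is at a fresh vertex, we move there. Otherwise we record a *miss* and try a second half-edge. If that also misses, or if there is no second half-edge, the attempt is abandoned.

We make $t$ attempts, so at most $\alpha\nu$ pairs are revealed and at most $3\alpha\nu/2$ vertices are visited. Given the past, each revealed pair is thus a miss with probability at most $3\alpha$. A step is fatal with probability at most $9\alpha^2+o(1)\le10\alpha^2$, where the $o(1)$ accounts for loops. So each attempt succeeds with conditional probability at least $0.9$. With high probability, there are at least $0.8t$ successes and at most $4\alpha^2\nu$ misses.

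A success gives a path with $L-1$ inner vertices, each with one *spare* half-edge. A spare half-edge can be paired only in a miss, and each miss pairs at most two of them. Hence at most $80\alpha^2\nu/L\le0.1t$ paths lose more than $L/10$ spare half-edges.

Now reveal the lengths along these paths. Drop the last vertex of each subdivided path if needed, so that it has an odd number of vertices. Given the earlier lengths, each inner vertex of the original path is a port with probability at least $2/5$. Since $L$ is large, each path has at least $0.3L$ such ports with probability at least $0.9$, independently of the others. With high probability we can therefore select $N=\lceil t/2\rceil$ paths, each having at least $L/5$ unpaired spare half-edges at ports.

The rest of the pairing is uniform, and the remaining lengths are independent. Take as rungs the edges of odd length that join these half-edges on different paths. There are at most $LN$ of them.

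Two disjoint families of $\lceil\varepsilon N\rceil$ paths carry at least $u=\varepsilon NL/5$ such half-edges each. Reveal $\lceil u/2\rceil$ pairs from the first family, one at a time, with their lengths. Each gives a rung to the second family with conditional probability at least $\frac12\cdot\frac{u/2}{4\nu}$. As $NL\ge\alpha\nu/6$, the probability of finding no rung is at most
$$\exp\Big(-\frac{u^2}{32\nu}\Big)\le\exp\Big(-\frac{\varepsilon^2\alpha L}{4800}N\Big)\le5^{-N}.$$
The last inequality holds for small $\alpha$, because $\alpha L\to\infty$ as $\alpha\to0$. Since $N=\Theta(\delta^3n)$, the bound follows from (★), Theorem 2 and Lemma 7. This completes the proof of Theorem 1. ∎

## 4. From joined graphs to conflict matrices: proof of Theorem 2

Put $s=\lceil\varepsilon n\rceil$. A maximum matching of $G$ leaves an independent set uncovered, so it misses fewer than $2s$ vertices. Let $V'$ be the set of covered vertices. Then $\mathrm{PM}(G[V'])$ is a face of $\mathrm M(G)$, and $s\le|V'|/4000$ for large $n$. If $G$ has a perfect matching, then $V'=V(G)$.

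After doubling $D$, Theorem 2 therefore follows from (1), Theorem 4 and the next statement.

**Proposition 8.** *Let $n$ be large and let $1\le s\le n/4000$ be an integer. Suppose that $G$ has $n$ vertices, a perfect matching $M_0$, and a spanning $s$-joined subgraph $G_0$ with at most $Dn$ edges. Then there is a $\beta m$-joined graph $\Gamma$ on $m\ge n/20$ vertices, with maximum degree at most $4D$, such that $C_\Gamma$ is a matrix of slacks of $\mathrm{PM}(G)$.*

*Proof.* Partition $V(G)$ into sets $W,K_1,K_2,O_1,O_2$ of size $\lfloor n/10\rfloor$ and sets $K_3,O_3$ of size at least $n/4-1$. Choose $W$ among the vertices of degree at most $4D$ in $G_0$, of which there are at least $n/2$.

Apply Lemma 6 to $G$, $M_0$ and the four sets $K_1,K_2,O_1,O_2$. Delete the resulting set $Z$, of size less than $8s$, from all seven parts, and keep their names. Put $K=K_1\cup K_2\cup K_3$ and $O=O_1\cup O_2\cup O_3$. By moving one vertex from $K_3$ to $O_3$ if necessary, we may assume that $|K|$ is even.

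Let $\Gamma=G_0[W]$ and $m=|W|$. Then $m\ge n/20$ and $s\le\beta m$, so $\Gamma$ has the stated degree and joinedness properties. Since $n$ and $|Z|$ are even, $|O|\equiv m\pmod2$.

*Claim. If $S\subset W$ and $|K|+|S|$ is even, then $G[K\cup S]$ has a perfect matching with no edge inside $S$. The same holds for $O$.*

We have $\big||K_1|+|S|-|K_2|\big|\le n/10+8s\le|K_3|$. So we can distribute $K_3$ to obtain a partition $K\cup S=A\sqcup B$ with $|A|=|B|$, $K_1\cup S\subset A$ and $K_2\subset B$.

Suppose that Hall's condition fails between $A$ and $B$ for some $X\subset A$, and put $Y=B\setminus\partial X$. There is no edge between $X$ and $Y$, and $|X|+|Y|>|A|$. One of the two sets has size less than $s$.

- If $|X|<s$, then $X$ has at least $|X|$ neighbours in $K_2$, contrary to the choice of $X$.
- If $|Y|<s$, then $Y$ has at least $|Y|$ neighbours in $K_1$. They all lie in $A\setminus X$, which has fewer than $|Y|$ elements.

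Both cases are impossible. The argument for $O$ is identical, so the claim holds.

Given a row $a=(R,z)$, the set $z^{-1}(1)$ has even size, and $|z^{-1}(0)|\equiv m\pmod 2$. Define a perfect matching $M_a$ of $G$ as the union of:

- the matching $R$;
- the edges of $M_0$ inside $Z$;
- the matchings given by the claim on $K\cup z^{-1}(1)$ and on $O\cup z^{-1}(0)$.

Given a column $y$, the set $U_y=K\cup y^{-1}(1)$ has odd size. An edge of $R$ leaves $U_y$ exactly when it is a conflict. A vertex of $W\setminus V(R)$ is matched into $K$ or into $O$ according to its colour in $z$, so its edge leaves $U_y$ exactly when that vertex is a conflict. No other edge of $M_a$ leaves $U_y$.

Hence $C_\Gamma(a,y)$ is the slack of $M_a$ in the inequality for $U_y$. ∎

## 5. Expansion and nonnegative rank: proof of Theorem 4

Suppose that
$$C_\Gamma(a,y)=\sum_{i=1}^rf_i(a)g_i(y),\qquad f_i,g_i\ge0,\qquad \ln r\le\frac{\beta^6}{36^2\Delta^3}\,m.\tag{2}$$
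We will reach a contradiction for large $m$. All norms below are $\ell_1$ norms.

### 5.1. Random rows and columns

Put $q=\beta/\Delta$. In a random *marking* $\sigma$, each edge of $\Gamma$ independently receives type $1$ with probability $q/2$, type $2$ with probability $q/2$, and no mark otherwise. A vertex set is *clean* if it meets no marked edge. A given vertex fails to be clean with probability at most $\beta$.

Given a colouring $\eta$, an edge is *active* if it is marked, it meets no other marked edge, and $\eta$ is constant on it. For $b\in\{0,1\}^E$ we make two definitions.

- For even $\eta$, let $a(\eta,\sigma,b)=(R,z)$. Here $R$ consists of the active edges of type $2$ and the active edges $e$ of type $1$ with $b_e=1$, and $z$ is the restriction of $\eta$.
- For odd $\eta$, let $y(\eta,\sigma,b)$ be obtained from $\eta$ by giving colour $b_e$ to both ends of each active edge $e$ of type $2$.

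Active edges are disjoint and monochromatic, so these are indeed a row and a column. If $\eta$ is odd and $H$ is a clean set of odd size, the conflicts between $a(\eta+H,\sigma,b)$ and $y(\eta,\sigma,b)$ are exactly the vertices of $H$.

Take $b$ uniform, and set
$$F_i(\eta)=\mathbb E_b\,f_i(a(\eta,\sigma,b)),\qquad G_i(\eta)=\mathbb E_b\,g_i(y(\eta,\sigma,b)),$$
leaving the dependence on $\sigma$ implicit. The row reads only the bits of edges of type $1$, and the column only those of type $2$. They are therefore independent, and (2) gives
$$\sum_iF_i(\eta+H)G_i(\eta)=|H|-1\tag{3}$$
for every odd $\eta$ and every clean set $H$ of odd size.

In particular, for a clean triple $H$ we have a probability vector
$$p_H(\eta,\sigma)=\Big(\tfrac12F_i(\eta+H)G_i(\eta)\Big)_{1\le i\le r}.$$
From now on, in expectations, $\eta$ is a uniform odd colouring independent of $\sigma$.

### 5.2. Changing two colours

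We begin with the two ends of an edge. Given a triple $H$, call an edge $e$ *available* for $(\eta,\sigma)$ if $e\cap H=\emptyset$, the set $H\cup e$ is clean, and $\eta$ is constant on $e$.

**Lemma 9.** *For every triple $H$,*
$$\mathbb E\sum_{e\text{ available}}\|p_H(\eta,\sigma)-p_H(\eta+e,\sigma)\|\le\frac{12}{q}\sqrt{\Delta m\ln r}.$$

*Proof.* Fix $(\eta,\sigma)$ with $H$ clean. Draw $b$ uniformly, and then draw an index $J$, equal to $i$ with probability
$$\tfrac12f_i(a(\eta+H,\sigma,b))\,g_i(y(\eta,\sigma,b)).$$
The law of $J$ is $p_H(\eta,\sigma)$. Let $p^{e,j}(\eta,\sigma)$ be its law given $b_e=j$, and put
$$d_e(\eta,\sigma)=\|p^{e,0}(\eta,\sigma)-p^{e,1}(\eta,\sigma)\|.$$
Set $d_e=0$ if $H$ is not clean.

Pinsker's inequality gives $I(J;b_e)\ge d_e^2/8$, where $I$ is mutual information in nats. The bits are independent, so $\sum_eI(J;b_e)\le I(J;b)\le\ln r$. By Cauchy–Schwarz and $|E|\le\Delta m/2$,
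$$\sum_ed_e(\eta,\sigma)\le2\sqrt{\Delta m\ln r}.\tag{4}$$

Now let $e$ be available, and let $j$ be its colour in $\eta$. Let $\sigma_1$ and $\sigma_2$ be obtained from $\sigma$ by marking $e$ with type $1$ and type $2$. In both, $e$ is active and $H$ is clean. Marking $e$ or changing its colour does not affect whether any other edge is active. Therefore
$$\begin{aligned}
p_H(\eta,\sigma)&=p^{e,0}(\eta,\sigma_1),\\
p^{e,1}(\eta,\sigma_1)&=p^{e,j}(\eta,\sigma_2),\\
p^{e,1-j}(\eta,\sigma_2)&=p^{e,1}(\eta+e,\sigma_1),\\
p^{e,0}(\eta+e,\sigma_1)&=p_H(\eta+e,\sigma).
\end{aligned}$$
Indeed, on each line the two sides use the same distribution of rows and columns. On the first and last lines, $e\notin R$, and both the row and the column give $e$ the colour $j$ or $1-j$, respectively. On the second and third lines, $e\in R$, and the column gives $e$ the colour $j$ or $1-j$, respectively.

By the triangle inequality,
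$$\|p_H(\eta,\sigma)-p_H(\eta+e,\sigma)\|\le d_e(\eta,\sigma_1)+d_e(\eta,\sigma_2)+d_e(\eta+e,\sigma_1).$$
Giving a prescribed type to the unmarked edge $e$ is an injective operation on markings, and it multiplies probabilities by at least $q/2$. Also, $\eta+e$ is a uniform odd colouring. So each of the three terms, restricted to the event that $e$ is available, has expectation at most $(2/q)\,\mathbb E\,d_e(\eta,\sigma)$. Summing over $e$ and applying (4) proves the lemma. ∎

We now pass from edges to arbitrary pairs.

**Lemma 10.** *Fix a triple $H$, and let $u,v$ be uniform distinct vertices of $W\setminus H$, independent of $(\eta,\sigma)$. For large $m$,*
$$\mathbb E\Big[\mathbf 1_{H\cup\{u,v\}\text{ clean}}\;\|p_H(\eta,\sigma)-p_H(\eta+\{u,v\},\sigma)\|\Big]\le18\beta.$$

*Proof.* The colouring $\zeta=\eta+\{u\}$ is a uniform even colouring, independent of $(u,v,\sigma)$. When $H$ is clean, put $\pi_w=p_H(\zeta+\{w\},\sigma)$ for $w\in W$. The norm in the statement is then $\|\pi_u-\pi_v\|$.

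With probability $1-o(1)$, at most $\beta m$ edges are marked and each colour appears at least $0.45m$ times in $\zeta$. Fix such a pair $(\zeta,\sigma)$, with $H$ clean. Let $A_j$ be the set of clean vertices outside $H$ that have colour $j$ in $\zeta$. Then $|A_0|,|A_1|\ge0.4m$.

Apply Lemma 6 to $\Gamma$ and the sets $A_0,A_1$, with $s=\lceil\beta m\rceil$ and the empty matching. This gives a set $Z$ with $|Z|<4s$. Let $\Lambda$ be the bipartite subgraph of $\Gamma$ between $A_0\setminus Z$ and $A_1\setminus Z$. Each of its sides has at least $m/4+2s$ vertices.

We check that $\Lambda$ is an expander. Let $S$ contain at most half of its vertices. Write $S_0,S_1$ for the parts of $S$ on the two sides, and assume by symmetry that $|S_0|\ge|S_1|$.

- If $|S_0|\le s$, then $S_0$ has at least $2|S_0|$ neighbours in $\Lambda$. At least $|S_0|\ge|S|/2$ of them lie outside $S$.
- If $|S_0|>s$, we use $|S_1|\le m/4$. At least $2s$ vertices of the other side lie outside $S$, and fewer than $s$ of them have no neighbour in $S_0$.

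In both cases at least $\beta|S|$ edges of $\Lambda$ leave $S$. Consequently, every $S\subset V(\Lambda)$ satisfies
$$|S|\,|V(\Lambda)\setminus S|\le\frac m\beta\,e_\Lambda(S,V(\Lambda)\setminus S).$$
Apply this to the level sets $\{w:\pi_w(i)>x\}$, integrate over $x>0$ and sum over $i$. We obtain the usual $\ell_1$ Poincaré inequality
$$\sum_{\{w,w'\}\subset V(\Lambda)}\|\pi_w-\pi_{w'}\|\le\frac m\beta\sum_{ww'\in E(\Lambda)}\|\pi_w-\pi_{w'}\|.$$

The pair $\{u,v\}$ is uniform among at least $m^2/3$ pairs. It meets $Z$ with probability at most $8\beta+o(1)$, and the norm is always at most $2$. If it is clean and avoids $Z$, it lies in $V(\Lambda)$. Given $(\zeta,\sigma)$, the expectation in the statement is thus at most
$$16\beta+o(1)+\frac3{\beta m}\sum_{ww'\in E(\Lambda)}\|\pi_w-\pi_{w'}\|.$$

If $e=ww'$ is an edge of $\Lambda$, then $\zeta(w)\ne\zeta(w')$. So $e$ is available for the colouring $\eta'=\zeta+\{w\}$, and $\zeta+\{w'\}=\eta'+e$. For a fixed edge $e$ of $\Gamma$ and a fixed end $w$, the colouring $\eta'$ is uniform among odd colourings. Hence Lemma 9 bounds the expectation of the last sum. Altogether we get at most
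$$16\beta+o(1)+\frac{36\Delta^{3/2}}{\beta^2}\sqrt{\frac{\ln r}m}\le17\beta+o(1),$$
by (2). ∎

### 5.3. Three conflicts against seven

Let $T$ be a clean set of seven vertices. For a triple $H\subset T$ and an odd colouring $\eta$, define
$$w_{H,i}(\eta)=\min_{\substack{Y\subset T\setminus H\\ |Y|\text{ even}}}F_i(\eta+H+Y)\,G_i(\eta+Y).$$
We bound the total of these quantities from above and from below.

**Lemma 11.** *For every $\sigma$ and every clean set $T$ of size seven,*
$$\mathbb E_\eta\sum_{H\subset T,\,|H|=3}\ \sum_iw_{H,i}(\eta)\le30.$$

*Proof.* Fix the colours outside $T$. All colourings in this proof agree with them, and $\langle\cdot\rangle$ denotes the average over the odd ones. Put $\mu_i=\langle F_i(\eta+T)G_i(\eta)\rangle$. By (3), $\sum_i\mu_i=6$.

We first show that $\langle w_{H,i}\rangle\le\mu_i$. Let $X=T\setminus H$. Since $\eta+X+T=\eta+H$, regrouping the factors gives
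$$\begin{aligned}
&\big[F_i(\eta+T)G_i(\eta)\big]\big[F_i(\eta+X+T)G_i(\eta+X)\big]\\
&\qquad=\big[F_i(\eta+H)G_i(\eta)\big]\big[F_i(\eta+H+X)G_i(\eta+X)\big]\ \ge\ w_{H,i}(\eta)^2.
\end{aligned}$$
The arithmetic mean of the two brackets on the first line is therefore at least $w_{H,i}(\eta)$. Each of these brackets has average $\mu_i$, which proves the inequality.

Next, fix $i$. We show that any two triples $H,H'$ with $\langle w_{H,i}\rangle>0$ and $\langle w_{H',i}\rangle>0$ share at least two vertices. By the definition of $w$, there are a pattern on $H$ and a pattern on $H'$ such that:

- $F_i(\zeta)>0$ for every even $\zeta$ with the given pattern on $H$;
- $G_i(\xi)>0$ for every odd $\xi$ with the given pattern on $H'$.

Suppose that $|H\cap H'|\le1$, and pick $x\in T\setminus(H\cup H')$. Choose $\zeta$ with the first pattern on $H$ and the second pattern on $H'\setminus H$, using the colour of $x$ to make $\zeta$ even.

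If the two patterns disagree at a common vertex $v$, put $\xi=\zeta+\{v\}$. Otherwise put $\xi=\zeta+\{x\}$. In both cases $\xi$ is odd and has the second pattern on $H'$, so $F_i(\zeta)G_i(\xi)>0$. But $\zeta$ and $\xi$ differ at a single clean vertex, so this product vanishes by (3). This is a contradiction.

Finally, a family of triples that pairwise share two vertices either has a common pair or lies inside a set of size four. Inside $T$, it thus has at most five members. Hence $\sum_{H,i}\langle w_{H,i}\rangle\le5\sum_i\mu_i=30$. ∎

*Proof of Theorem 4.* Choose an ordered list $T$ of seven distinct vertices uniformly, independently of $(\eta,\sigma)$. It is clean with probability at least $1-7\beta$. Fix three positions in the list, and let $H$ be the corresponding triple.

Suppose that $T$ is clean. For two probability vectors, the sum of the positive parts of their difference is half their $\ell_1$ distance. Therefore
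$$\sum_iw_{H,i}(\eta)=2\sum_i\min_Yp_H(\eta+Y,\sigma)_i\ \ge\ 2-\sum_{Y\ne\emptyset}\|p_H(\eta,\sigma)-p_H(\eta+Y,\sigma)\|,$$
where $Y$ runs over the even subsets of $T\setminus H$.

The nonempty sets $Y$ are six pairs and one set of size four. Split the latter into two pairs by the triangle inequality. This leaves eight terms. Lemma 10 applies to each, because changing two colours preserves the law of $\eta$ and its independence from $(T,\sigma)$. So
$$\mathbb E\Big[\mathbf 1_{T\text{ clean}}\sum_iw_{H,i}(\eta)\Big]\ge2(1-7\beta)-8\cdot18\beta=1.21.$$

Summing over the $35$ choices of three positions gives more than $42$, whereas Lemma 11 bounds this sum by $30$. Hence (2) is impossible, and Theorem 4 holds with $c=\beta^6/(36^2\Delta^3)$. ∎
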